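\documentclass{amsart}

\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\wh}{\widehat}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\diag}{\operatorname{diag}}

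\begin{document}
\title{Lubin's conjecture in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubin conjectured that a non-invertible $p$-adic power series $f$ which commutes with an invertible series $u$ of infinite order comes from a formal group. We consider this problem on the open polydisc of any dimension, for finite maps $f$ whose iterates have simple roots. We construct the formal group if the Jacobian matrix of $f$ is a scalar multiple of an invertible integral matrix. We also construct it if $u$ has scalar linear part and an iterate of $f$ has vanishing differential on the special fibre. In one variable, both conditions are automatic.

In every dimension $\geq 2$, we show that the conjecture is false without such a condition, even up to semiconjugacy. The counterexamples come from the sigma function of a supersingular elliptic curve. As a further application of the method, we characterise the scalar automorphisms of $p$-divisible formal groups by the multipliers of their periodic points.
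\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$ with ring of integers $\O$ and uniformiser $\varpi$, and let $R=\O[[X_1,\dots,X_d]]$. The $d$-tuples of elements of $R$ without constant term form a monoid $\cS_d$ under composition, which acts on the open unit polydisc $D$ over $\Kb$. Every formal group over $\O$ provides commuting elements of $\cS_d$, for example $[p]$ and $[1+p]$. For $d=1$, Lubin \cite{Lubin} suggested that this is essentially the only way in which a non-invertible series $f$ can commute with an invertible series $u$ of infinite order. If $f$ has finite Weierstrass degree and its iterates have simple roots, the expectation is that $f$ and $u$ are themselves endomorphisms of a formal group, see \cite{Sarkis,Berger16}. In general one has to allow for a semiconjugacy.

Over $K$, the group is easy to find. There is a series $\lambda=X+\dots$ that linearises $f$ and $u$, and the only candidate is
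\begin{equation}\label{eq:F}
F(X,Y)=\lambda^{-1}\big(\lambda(X)+\lambda(Y)\big).
\end{equation}
The problem is to show that $F$ has coefficients in $\O$.

In this article, we study the problem for arbitrary $d$. First, we prove the conjecture under either of two conditions on differentials, both of which always hold for $d=1$. Second, we show that $F$ can be constructed from $u$ alone if all periodic points of $u$ have the same multiplier. Third, we show that for $d\geq 2$ the unrestricted conjecture is false.

\subsection{Formal groups from commuting pairs}
We write $df$ for the Jacobian matrix of $f\in\cS_d$ and $f^n$ for its $n$-th iterate. We call $f$ \textbf{finite} if $R/(\varpi,f_1,\dots,f_d)$ has finite length. A root $x\in D$ of $f$ is \textbf{simple} if $df(x)$ is invertible.

\begin{Definition}\label{d:pair}
A \textbf{Lubin pair} is a pair $(f,u)$ of commuting elements of $\cS_d$ such that:
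\begin{enumerate}
\item $f$ is finite, $df(0)$ is nilpotent modulo $\varpi$, and all roots of all $f^n$ are simple;
\item $u$ is invertible, and no eigenvalue of $du(0)$ is a root of unity.
\end{enumerate}
It \textbf{comes from a formal group} if there is a formal group law over $\O$ of which $f$ and $u$ are endomorphisms.
\end{Definition}

The condition on eigenvalues is the analogue of $u$ having infinite order. It excludes products in which $u$ acts trivially on one factor. Our first result is the following.

\begin{Theorem}\label{t:main}
Let $(f,u)$ be a Lubin pair in any dimension $d$. Assume one of the following:
\begin{enumerate}[(A)]
\item $df\in\alpha\cdot\GL_d(R)$ for some $\alpha\in\O$.
\item $du(0)$ is a scalar, and $df^m\equiv 0\bmod\varpi$ for some $m\geq 1$.
\end{enumerate}
Then $(f,u)$ comes from a formal group. This group is unique and has finite height.
\end{Theorem}

Condition (A) places no further restriction on $u$. It holds for example if $f$ lifts a power of Frobenius and $df(0)\in\varpi\GL_d(\O)$. For $d=1$, both conditions are automatic (Lemma~\ref{l:pairs}), so the theorem includes the simple-root form of the conjecture in one variable. From (B), we obtain a dynamical characterisation of contracting isogenies:

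\begin{Corollary}\label{c:isogenies}
Let $f\in\cS_d$ be finite, with $df(0)$ nilpotent modulo $\varpi$. Then $f$ is an endomorphism of a formal group over $\O$ if and only if the following three conditions hold: the iterates of $f$ have simple roots, $df^m\equiv0\bmod\varpi$ for some $m$, and $f$ commutes with an invertible $u\in\cS_d$ whose linear part is a scalar of infinite order.
\end{Corollary}

\subsection{Multipliers of periodic points}
In case (B), the only role of $f$ is to control the periodic points of $u$. In fact, we prove a statement in which $f$ does not appear:

\begin{Theorem}\label{t:multipliers}
Let $u\in\cS_d$ be such that $du(0)$ is a scalar $\mu\in\O^\times$ that is not a root of unity. Then the following are equivalent:
\begin{enumerate}
\item $u$ is an automorphism of a formal group of finite height over $\O$.
\item For all $n\geq1$, the tuple $u^n-X$ is finite, and $du^n(x)=\mu^n$ at every fixed point $x\in D$ of $u^n$.
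\end{enumerate}
\end{Theorem}

In particular, condition (2) forces $u$ to commute with a finite non-invertible map.

The idea behind both theorems is as follows. For highly divisible $N$, the displacement $g=u^N-X$ behaves like a second set of variables, independent of $X$. For an integer $t$, the integral tuple $u^{Nt}-X$ can be expanded in powers of $g$. As $N\to0$ in $\wh\Z$, this expansion approaches the dilation with centre $X$ and ratio $t$ for the group law \eqref{eq:F}. To make this precise, we compute the expansion on the fixed points of $u^N$, one degree at a time. The fixed point scheme is a flat complete intersection, so dividing by powers of $g$ introduces no denominators. This shows that the dilations are integral, and from them we recover $F$.

\subsection{Pairs with no formal group in the background}
In dimension $\geq2$, some condition like (A) or (B) is needed, and allowing a semiconjugacy does not change this:

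\begin{Theorem}\label{t:counterexample}
For every prime $p$ and every $d\geq2$, there is a Lubin pair $(f,u)$ of dimension $d$ over $\Z_p$ with $df\equiv0\bmod p$ that does not come from a formal group. More strongly, let $L|\Q_p$ be finite and let $\varphi$ be an endomorphism of a $d$-dimensional formal group over $\O_L$. Then there is no finite tuple $h$ over $\O_L$ such that $h\circ\varphi=f^m\circ h$ for some $m\geq1$.
\end{Theorem}

For $d=2$, the pair lives on a $\wh{\mathbb G}_m$-torsor over the formal group of a supersingular elliptic curve. It is given explicitly in terms of division polynomials.

\subsection{Relation to earlier work, and open questions}
In one variable, Lubin \cite{Lubin} showed that the roots of the iterates of $f$ are the periodic points of $u$. Lemma~\ref{l:pairs}.(1) is the part of this that we need. Cases of his conjecture were obtained by Li \cite{Li}, Laubie--Movahhedi--Salinier \cite{LMS} and Sarkis \cite{Sarkis}. Specter \cite{Specter} settled the case of height one over $\Z_p$ using $p$-adic Hodge theory. Berger \cite{Berger16,Berger19} treated full commuting families, as well as some cases that require a semiconjugacy. These works rely on tools that are special to one variable, such as Newton polygons and the field of norms. In two variables, Abdellatif--Sarkar \cite{AS} have constructed formal groups of Lubin--Tate type and begun to study the associated dynamical systems.

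The idea that high powers of an automorphism act like translation by an independent variable is due to Chai \cite{Chai}. He uses it in characteristic $p$ to classify invariant subvarieties of a formal group that is already given. Theorem~\ref{t:main} is a $p$-adic counterpart to the theorem of Dinh--Sibony \cite{DS} on commuting endomorphisms of complex projective space. Theorem~\ref{t:multipliers} resembles the rigidity of Anosov maps with conformal periodic data \cite{dlL,KS}, where one likewise assembles local linearisations into an invariant affine structure. The obstruction behind Theorem~\ref{t:counterexample} is the known fact that the integral sigma function of Mazur--Tate \cite{MT} has no supersingular analogue.

We leave three questions open. We do not treat maps whose iterates have multiple roots. We do not classify the Lubin pairs that satisfy neither (A) nor (B). Finally, we do not know whether the congruence in (B), which is necessary for the conclusion, already follows from the other hypotheses when $d\geq2$.

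\section*{Setup, conventions and notation}
Let $\m$ be the maximal ideal of $R$. The ring $R$ is compact for the $\m$-adic topology, and evaluation at any $x\in D$ is continuous. We equip $R_K:=R[1/p]$ with the Gauss norm, for which $R$ is open. We call a power series \textbf{bounded} if it has bounded coefficients. The ring $R_K$ is regular. Its maximal ideals have height $d$ and are the kernels of the evaluations at points of $D$, see \cite[\S7.1]{dJ}. For $x\in D$ we set $\wh\O_x:=\Kb[[X-x]]$, with maximal ideal $\m_x$. Taylor expansion defines a map $R_K\to\wh\O_x$, which we omit from the notation. For a ring $B$ and a second tuple of variables $Y=(Y_1,\dots,Y_d)$, we write $B[Y]_j$ for the homogeneous polynomials of degree $j$.

For $g\in\cS_d$, we write $(g)$ for the ideal generated by its components. If $g$ is finite, then $\varpi,g_1,\dots,g_d$ is a regular sequence in any order, $R$ is finite free over $\O[[g]]$, and $g:D\to D$ is surjective. Compositions of finite tuples are finite. If $h\circ g$ is finite, then so is $g$.

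All formal group laws are commutative. The logarithm $\ell=X+\dots$ of a formal group law over $\O$ satisfies $d\ell\in\GL_d(R)$, and hence converges on $D$. For any endomorphism $\varphi$ we have $\ell\circ\varphi=d\varphi(0)\ell$, and thus
\begin{equation}\label{eq:endo}
d\varphi=d\ell(\varphi(X))^{-1}\cdot d\varphi(0)\cdot d\ell(X).
\end{equation}
The group has finite height if $[p]$ is finite. Non-resonant matrices and formal linearisation are recalled in Appendix~\ref{s:appendix}.

\section{Periodic points}
In this section we collect the properties of fixed point schemes that we need.

\subsection{Division along a finite set}
The following lemma is the source of all integrality statements in this article.

\begin{Lemma}\label{l:division}
Let $g\in\cS_d$ be finite with only simple roots, and let $Z\subseteq D$ be its set of roots. Let $j\geq1$. If $h\in R$ lies in $\m_x^j$ for all $x\in Z$, then $h\in(g)^j$.
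\end{Lemma}
\begin{proof}
Let $I=(g)$. As $g_1,\dots,g_d,\varpi$ is a regular sequence, $R/I$ is finite free over $\O$ and each $I^i/I^{i+1}$ is finite free over $R/I$. Hence $R/I^j$ is finite free over $\O$. It therefore embeds into
\[R/I^j\otimes_\O\Kb=\textstyle\prod_{x\in Z}\wh\O_x/I^j\wh\O_x.\]
Since the roots are simple, we have $I\wh\O_x=\m_x$ for all $x\in Z$.
\end{proof}

\begin{Definition}
Let $u\in\cS_d$ be invertible. We denote by $\Per(u)\subseteq D$ its set of periodic points. We say that $u$ has \textbf{finite height} if $u^n-X$ is finite for all $n\geq1$.
\end{Definition}

\begin{Lemma}\label{l:density}
Let $u\in\cS_d$ be invertible of finite height, and assume that all $u^n-X$ have only simple roots. Then any element of $R_K$ that vanishes on $\Per(u)$ is zero.
\end{Lemma}
\begin{proof}
We may assume that the element lies in $R$. By Lemma~\ref{l:division}, it then lies in $(u^n-X)$ for all $n$. For any $i$, the automorphism of the finite ring $R/\m^i$ induced by $u$ has finite order, so $(u^n-X)\subseteq\m^i$ for some $n$.
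\end{proof}

\subsection{Periodic points of Lubin pairs}
For $d=1$, finite height just means that $u$ has infinite order modulo $\varpi$. For $d\geq2$, we have to rule out that an iterate of $u$ fixes a curve in the special fibre. This is what the congruence in (B) is used for.

\begin{Lemma}\label{l:pairs}
Let $(f,u)$ be a Lubin pair and let $\mu=du(0)$.
\begin{enumerate}
\item If $u^n(x)=x$, then $x$ is a root of an iterate of $f$, and $du^n(x)$ is conjugate to $\mu^n$.
\item If $df^m\equiv0\bmod\varpi$ for some $m$, then $u$ has finite height.
\item If $d=1$, then conditions (A) and (B) of Theorem~\ref{t:main} hold.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) A suitable iterate $f^m$ satisfies $|f^m(y)|\leq\max(|\varpi||y|,|y|^2)$ on $D$. Hence $f^a(x)\to0$ for $a\to\infty$. All of these points are fixed by $u^n$. As $\mu^n-1$ is invertible, $0$ is an isolated fixed point of $u^n$, so $f^a(x)=0$ for some $a\geq1$. The chain rule gives $df^a(x)\,du^n(x)=\mu^n\,df^a(x)$, and $df^a(x)$ is invertible.

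(2) After replacing $f$ by $f^m$, we may assume that $df\equiv0\bmod\varpi$. Let $g=u^n-X$ and $I=(g)$. By (1), the roots of $g$ are simple. Thus the localisations of $R_K/IR_K$ at maximal ideals are fields, so this Noetherian ring is a finite product of fields. Again by (1), a single iterate $f^a$ vanishes at its finitely many points. Hence there is $b\geq1$ with
\begin{equation}\label{eq:torsion}
\varpi^b\cdot(f^a)\subseteq I.
\end{equation}
Let $\mathfrak a=\varpi R+I$. Since $f$ commutes with $u^n$, we have
\[g\circ f=f(X+g)-f(X)\equiv df\cdot g\mod I^2.\]
Thus substitution of $f$ maps $I$ into $\mathfrak aI$, and $\mathfrak a$ into $\mathfrak a$. By induction, substitution of $f^b$ maps $I$ into $\mathfrak a^{b+1}$. Applied to \eqref{eq:torsion}, this gives
\[\varpi^b\cdot(f^{a+b})\subseteq\mathfrak a^{b+1}.\]
Let now $\mathfrak p\supseteq\mathfrak a$ be a prime ideal. The order function of the regular local ring $R_{\mathfrak p}$ is a valuation, and $\varpi$ has order $1$ because $R_{\mathfrak p}/\varpi$ is regular. It follows that $(f^{a+b})\subseteq\mathfrak p$. As $f^{a+b}$ is finite, this forces $\mathfrak p=\m$. Hence $g$ is finite.

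(3) The non-zero series $f'$ has finitely many roots in $D$. By the chain rule, $u$ permutes them, so they are periodic. By (1), any such root would be a multiple root of an iterate of $f$. Hence there is none, and $f'\in f'(0)R^\times$ by Weierstrass preparation.
\end{proof}

\section{From local linearisations to a formal group}
The goal of this section is to prove an integrality criterion, Theorem~\ref{t:criterion}, from which we will deduce both Theorem~\ref{t:main} and Theorem~\ref{t:multipliers}.

\subsection{Normal coordinates and dilations}
We first encode a formal affine structure in a way that does not depend on the choice of linear coordinates.

\begin{Definition}
A \textbf{chart} at $x\in D$ is a $d$-tuple $\lambda_x$ of generators of $\m_x$. Its \textbf{normal coordinates} are
\[\Lambda_x(X,Y):=d\lambda_x(X)^{-1}\big(\lambda_x(X+Y)-\lambda_x(X)\big)=\textstyle\sum_{j\geq1}\Gamma_{x,j}(X,Y),\]
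where $\Gamma_{x,j}\in\wh\O_x[Y]_j^d$ and $\Gamma_{x,1}=Y$.
\end{Definition}

Let $s\in\cS_d$, and suppose that charts at $x$ and $s(x)$ satisfy $\lambda_{s(x)}\circ s=A\lambda_x$ with $A\in\GL_d(\Kb)$. Then $d\lambda_{s(x)}(s(X))^{-1}A=ds\cdot d\lambda_x^{-1}$, and therefore
\begin{equation}\label{eq:functorial}
\Lambda_{s(x)}\big(s(X),\,s(X+Y)-s(X)\big)=ds(X)\cdot\Lambda_x(X,Y).
\end{equation}

\begin{Definition}\label{d:dilation}
Let $B$ be a ring and let $\Lambda=\sum_{j\geq1}\Gamma_j$ with $\Gamma_j\in B[Y]_j^d$ and $\Gamma_1=Y$. For $T\in M_d(B)$, the \textbf{dilation} with ratio $T$ is the unique tuple $\delta_T=\sum_{j\geq1}\delta_{T,j}$ with $\delta_{T,j}\in B[Y]_j^d$ such that
\[\Lambda(\delta_T(Y))=T\cdot\Lambda(Y).\]
For $B=\wh\O_x$ and $\Lambda=\Lambda_x$, we denote it by $\delta_{x,T}(X,Y)$.
\end{Definition}

The coefficients of $\delta_{T,j}$ are universal polynomials in the entries of $T$ and the coefficients of $\Gamma_2,\dots,\Gamma_j$. In particular, $\delta_{T,j}$ is defined as soon as $\Gamma_1,\dots,\Gamma_j$ are given. We have $\delta_{T,1}=TY$. For a scalar $t$ and $j\geq2$, comparing terms of degree $j$ gives
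\begin{equation}\label{eq:leading}
\delta_{t,j}=(t-t^j)\Gamma_j+(\text{a universal expression in $t$ and }\Gamma_1,\dots,\Gamma_{j-1}).
\end{equation}

\subsection{The integrality criterion}
For the rest of this section, $u\in\cS_d$ is invertible, and no eigenvalue of $\mu:=du(0)\in\GL_d(\O)$ is a root of unity. We set $P:=\Per(u)$.

\begin{Definition}\label{d:atlas}
A \textbf{linearising atlas} for $u$ is a family of charts $(\lambda_x)_{x\in P}$, with $\lambda_0\in K[[X]]^d$ and $d\lambda_0(0)=1$, that has the following properties:
\begin{enumerate}[(a)]
\item If $u^n(x)=x$, then $\lambda_x\circ u^n=\mu^n\lambda_x$.
\item There is $M\in M_d(R_K)$ such that $M=d\lambda_x^{-1}\cdot\mu\cdot d\lambda_x$ in $M_d(\wh\O_x)$ for all $x\in P$.
\item There is $s\in\cS_d$ commuting with $u$ such that for all $x\in P$, we have $\lambda_{s(x)}\circ s\in\GL_d(\Kb)\lambda_x$, and the forward $s$-orbit of $x$ contains a fixed point $y$ of some $s^n$ for which $ds^n(y)$ is non-resonant.
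\end{enumerate}
\end{Definition}

\begin{Theorem}\label{t:criterion}
Assume that $u$ has finite height, and let $(\lambda_x)_{x\in P}$ be a linearising atlas. Then $F(X,Y)=\lambda_0^{-1}(\lambda_0(X)+\lambda_0(Y))$ is a formal group law over $\O$ of finite height.
\end{Theorem}

The proof occupies the next two subsections. By (a), the roots of all $u^n-X$ are simple, so Lemmas~\ref{l:division} and~\ref{l:density} apply.

\subsection{Integrality of the dilations}
We first show that the normal coordinates at the various periodic points are Taylor expansions of one global series.

\begin{Proposition}\label{p:dilations}
In the situation of Theorem~\ref{t:criterion}, the following hold for all $j\geq1$:
\begin{enumerate}
\item There is $\Gamma_j\in R_K[Y]_j^d$ whose image in $\wh\O_x[Y]_j^d$ is $\Gamma_{x,j}$ for every $x\in P$.
\item For every integer $t\geq1$, the tuple $\delta_{t,j}$ formed from $\Gamma_1,\dots,\Gamma_j$ lies in $R[Y]_j^d$.
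\end{enumerate}
\end{Proposition}
\begin{proof}
Both parts are clear for $j=1$. Let $j\geq2$ and assume that they hold in all degrees $<j$.

\medskip

\textbf{Step 1: Interpolating the values.} Fix an integer $t\geq1$. We claim that there is $Q_t\in R[Y]_j^d$ such that
\begin{equation}\label{eq:values}
Q_t(x,Y)=\delta_{x,t,j}(x,Y)\quad\text{for all }x\in P.
\end{equation}
For $k\geq1$ let $N=k!$ and $g=u^N-X$. Let $Z_k$ be the set of roots of $g$, so that $P$ is the increasing union of the $Z_k$. Set
\[T_k:=1+M^N+\dots+M^{(t-1)N}\in M_d(R_K).\]
By (b) for $x=0$, sending $\mu\mapsto M$ defines a homomorphism of $K$-algebras $K[\mu]\to M_d(R_K)$. It is continuous because the source has finite dimension. As $\mu^{k!}\to1$, we deduce that $T_k\to t$ in the Gauss norm. Hence $\delta_{T_k,i}\to\delta_{t,i}$ in the Gauss norm for each $i<j$. Since $R$ is open in $R_K$, the induction hypothesis shows that $\delta_{T_k,i}\in R[Y]_i^d$ for all $i<j$ once $k$ is large. For such $k$, we thus have
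\[h_k:=u^{Nt}-X-\textstyle\sum_{i<j}\delta_{T_k,i}(X,g)\in R^d.\]

Let $x\in Z_k$. By (a) and (b),
\[\Lambda_x(X,u^{Nt}-X)=d\lambda_x^{-1}(\mu^{Nt}-1)\lambda_x=T_k\cdot d\lambda_x^{-1}(\mu^N-1)\lambda_x=T_k\cdot\Lambda_x(X,g).\]
In other words, $u^{Nt}-X=\delta_{x,T_k}(X,g)$ in $\wh\O_x^d$. For $i<j$, part (1) shows that $\delta_{x,T_k,i}$ is the Taylor expansion of $\delta_{T_k,i}$. Consequently
\[h_k\equiv\delta_{x,T_k,j}(x,g)\mod\m_x^{j+1}.\]
In particular, the components of $h_k$ lie in $\m_x^j$ for all $x\in Z_k$. By Lemma~\ref{l:division}, we can therefore write $h_k=Q_{t,k}(X,g)$ with $Q_{t,k}\in R[Y]_j^d$. As $g$ is a system of coordinates at $x$, it follows that
\[Q_{t,k}(x,Y)=\delta_{x,T_k,j}(x,Y)\quad\text{for all }x\in Z_k.\]
For fixed $x\in P$, the right hand side converges to $\delta_{x,t,j}(x,Y)$ as $k\to\infty$, because $T_k(x)\to t$. Since $R$ is compact, a subsequence of the $Q_{t,k}$ converges $\m$-adically. Its limit $Q_t$ satisfies \eqref{eq:values}.

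\medskip

\textbf{Step 2: From values to Taylor expansions.} Combining \eqref{eq:values} for $t=2$ with \eqref{eq:leading} and the induction hypothesis, we find $\Gamma_j\in R_K[Y]_j^d$ such that
\[\Gamma_j(x,Y)=\Gamma_{x,j}(x,Y)\quad\text{for all }x\in P.\]
We need to show that $\Theta_x:=\Gamma_j-\Gamma_{x,j}\in\wh\O_x[Y]_j^d$ vanishes. Let $s$ be as in (c). Let $E\in R_K[Y]_j^d$ be the part of degree $j$ in $Y$ of $\sum_{i<j}\Gamma_i(s(X),s(X+Y)-s(X))$. Then the part of degree $j$ of \eqref{eq:functorial} reads
\[\Gamma_{s(x),j}(s(X),ds\cdot Y)+E=ds\cdot\Gamma_{x,j}(X,Y).\]
Setting $X=x$, we see that the equation
\[\Gamma_j(s(X),ds\cdot Y)+E=ds\cdot\Gamma_j(X,Y)\]
holds at every point of $P$. By Lemma~\ref{l:density}, it holds in $R_K[Y]_j^d$. Subtracting the two equations, we obtain
\begin{equation}\label{eq:tensor}
\Theta_{s(x)}(s(X),ds\cdot Y)=ds\cdot\Theta_x(X,Y).
\end{equation}
As $ds(x)$ is invertible, $\Theta_{s(x)}=0$ implies $\Theta_x=0$. By (c), it thus suffices to treat a point $y\in P$ with $s^n(y)=y$ and $\lambda_y\circ s^n=A\lambda_y$ for a non-resonant matrix $A$. In the coordinates $W=\lambda_y(X)$ and $V=d\lambda_y\cdot Y$, set $\Theta(W,V):=d\lambda_y\cdot\Theta_y(X,Y)$. Then \eqref{eq:tensor}, iterated $n$ times, says that
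\[\Theta(AW,AV)=A\Theta(W,V).\]
All terms of $\Theta$ have total degree $\geq j\geq2$, so $\Theta=0$ by Lemma~\ref{l:resonance}.(1). This proves (1).

\medskip

\textbf{Step 3: Conclusion.} By (1) and \eqref{eq:values}, the elements $\delta_{t,j}$ and $Q_t$ of $R_K[Y]_j^d$ agree on $P$. They are equal by Lemma~\ref{l:density}, which proves (2).
\end{proof}

\subsection{From dilations to the group law}
For odd $p$, one can recover $F$ directly from the dilation with ratio $2$. The following argument works for all $p$, and it also shows that $F$ has finite height.

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Write $\lambda=\lambda_0$, and set $[a]:=\lambda^{-1}(a\lambda)$ for $a\in M_d(K)$, so that $u=[\mu]$. By Definition~\ref{d:dilation},
\[E_t(X,Y):=\lambda^{-1}\big((1-t)\lambda(X)+t\lambda(Y)\big)=X+\delta_{0,t}(X,Y-X).\]
By Proposition~\ref{p:dilations}, this has coefficients in $\O$ for all integers $t\geq1$. Each coefficient is a polynomial in $t$, so the same holds for all $t\in\Z_p$. Hence $[t]=E_t(0,X)$ is integral for $t\in\Z_p$, and so is
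\[F_p(X,Y):=E_p\big([(1-p)^{-1}](X),Y\big)=\lambda^{-1}\big(\lambda(X)+p\lambda(Y)\big).\]

Next, we show that $[p]$ is finite. The set of $a$ for which $[a]$ is integral contains $\Z_p\mu^i$ for all $i\geq0$. Using $F_p$, we see that it is stable under $(a,b)\mapsto a+pb$. It therefore contains $p\Z_p[\mu]$. Since $\mu^{k!}\to1$ in the finite $\Z_p$-algebra $\Z_p[\mu]$, there is $N\geq 1$ such that $\mu^N=1+p^2b$ with $b\in p\Z_p[\mu]$. Then
\[u^N=F_p\big(X,[b]\circ[p]\big)\equiv X\mod([p]).\]
As $u^N-X$ is finite, so is $[p]$.

Let $R'\subseteq R$ be the ring of power series over $\O$ in the components of $[p]$. Then $R$ is finite free over the local ring $R'$, with a basis that contains $1$. Inside $\O[[X,Y]]=R\wh\otimes_\O R$, we thus have
\[(R'\wh\otimes_\O R)\cap(R\wh\otimes_\O R')=R'\wh\otimes_\O R'.\]
The components of
\[F\big([p](X),[p](Y)\big)=F_p\big([p](X),Y\big)=F_p\big([p](Y),X\big)\]
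lie in this intersection. Hence this tuple equals $F'([p](X),[p](Y))$ for some $F'$ with coefficients in $\O$. As $[p]$ is formally invertible over $K$, we conclude that $F=F'$.
\end{proof}

\section{Applications to commuting pairs and multipliers}
We now construct linearising atlases in the two situations of the introduction.

\subsection{Automorphisms with constant multiplier}

\begin{proof}[Proof of Theorem~\ref{t:multipliers}]
Assume (1), and let $F$ be the formal group. Then $du^n(x)=\mu^n$ at fixed points of $u^n$ by \eqref{eq:endo}. The ideal $(u^n-X)$ is also generated by the components of the endomorphism $u^n-_FX$. This endomorphism divides a power of $[p]$ in the subring $\Z_p[\mu]$ of $\End(F)$, so it is finite.

Conversely, assume (2). For $x\in\Per(u)$ of exact period $n$, the scalar $\mu^n$ is non-resonant. By Lemma~\ref{l:resonance}.(2), there is a unique chart $\lambda_x$ with $d\lambda_x(x)=1$ and $\lambda_x\circ u^n=\mu^n\lambda_x$, and $\lambda_0$ is defined over $K$. These charts satisfy Definition~\ref{d:atlas}.(a). They satisfy (b) with $M=\mu$. The tuple $\lambda_{u(x)}\circ u\circ\lambda_x^{-1}$ commutes with $\mu^n$, so it is linear by Lemma~\ref{l:resonance}.(1). Thus (c) holds with $s=u$, and Theorem~\ref{t:criterion} gives (1).
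\end{proof}

\begin{Example}
It is not enough to ask that the multipliers agree up to inversion. The Gross--Hopkins period map \cite{GH} is an \'etale surjection $D\to\mathbb P^1$ from the Lubin--Tate disc of height two. A suitable unit of the unramified quadratic extension of $\Q_p$ acts on $D$ by some $u\in\cS_1$ and on $\mathbb P^1$ by $w\mapsto\mu w$, with $\mu$ of infinite order. The periodic points of $u$ are the points above $0$ and $\infty$. At a fixed point of $u^n$, the multiplier is $\mu^n$ in the first case and $\mu^{-n}$ in the second. So $u$ is not an automorphism of a formal group.
\end{Example}

\subsection{Lubin pairs}
If $df(0)$ is non-resonant, then by Lemma~\ref{l:resonance}.(2) there is a unique $\lambda=X+\dots$ that linearises $f$, and it also linearises $u$. In this case, the group law \eqref{eq:F} is integral as soon as its invariant differentials are:

\begin{Proposition}\label{p:differentials}
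Let $(f,u)$ be a Lubin pair for which $A=df(0)$ is non-resonant. Then $(f,u)$ comes from a formal group if and only if $d\lambda\in M_d(R)$. In this case, the group has finite height.
\end{Proposition}
\begin{proof}
The logarithm of such a formal group must be $\lambda$, so the condition is necessary.

Conversely, assume that $d\lambda\in M_d(R)$. As $d\lambda(0)=1$, we have $d\lambda\in\GL_d(R)$, and $\lambda$ converges on $D$. For large $m$,
\[df^m=d\lambda(f^m(X))^{-1}\cdot A^m\cdot d\lambda\equiv0\mod\varpi,\]
so $u$ has finite height by Lemma~\ref{l:pairs}.(2). Let $\mu=du(0)$. If $u^n(x)=x$, then $(\mu^n-1)\lambda(x)=0$, and hence $\lambda(x)=0$. The Taylor expansion $\lambda_x$ of $\lambda$ at $x$ is thus a chart. These charts satisfy Definition~\ref{d:atlas}.(a), and (b) holds with $M=d\lambda^{-1}\cdot\mu\cdot d\lambda$. By Lemma~\ref{l:pairs}.(1), condition (c) holds with $s=f$ and $y=0$. We conclude by Theorem~\ref{t:criterion}.
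\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume (A). Then $0<|\alpha|<1$, and $A=df(0)$ lies in $\alpha\GL_d(\O)$, so it is non-resonant. The matrices $G_n:=A^{-n}df^n$ lie in $\GL_d(R)$ and satisfy
\[G_{n+1}=A^{-n}\big(A^{-1}df(f^n(X))\big)A^n\cdot G_n,\qquad G_n(f(X))\cdot df=A\,G_{n+1}.\]
Since $(f^n)\subseteq\m^{n+1}$, we have $A^{-1}df(f^n(X))\equiv1\bmod\m^{n+1}$. Conjugation by $A$ preserves this congruence. By the first equation, the $G_n$ therefore converge $\m$-adically to some $G\in\GL_d(R)$ with $G(0)=1$. As a limit of Jacobian matrices, $G$ is the Jacobian matrix of a tuple $\lambda'$ over $K$ without constant term. The second equation shows that $\lambda'\circ f=A\lambda'$, so $\lambda'=\lambda$. Now Proposition~\ref{p:differentials} applies.

Assume (B). By Lemma~\ref{l:pairs}, $u$ satisfies condition (2) of Theorem~\ref{t:multipliers}. It is thus an automorphism of a formal group $F$ of finite height. By Lemma~\ref{l:resonance}.(2), the logarithm of $F$ also linearises $f$, so $f\in\End(F)$.

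In both cases the group is unique, as its logarithm linearises a tuple with non-resonant linear part.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:isogenies}]
The conditions are sufficient by Theorem~\ref{t:main}.(B). Conversely, let $f$ be an endomorphism of a formal group. Then $f$ is formally conjugate to $df(0)$, and $0$ is an isolated root of $f$, so $df(0)$ is invertible over $K$. Now \eqref{eq:endo} gives the first two conditions, and for the third we take $u=[1+p]$.
\end{proof}

\section{Counterexamples from supersingular elliptic curves}
In this section we prove Theorem~\ref{t:counterexample}.

\subsection{Construction of the pair}
Let $E$ be an elliptic curve over $\Z_p$ whose special fibre $\overline E$ is supersingular. Such a curve exists for every $p$. Let $t$ be the usual parameter at the origin of a Weierstrass model, let $[n](t)$ be the multiplication series of the formal group, and let $z=t+\dots$ be its logarithm. The invariant derivation $\partial=d/dz$ is a vector field on $E$ over $\Z_p$. Let $\sigma=z+\dots\in\Q_p[[z]]$ be the formal Weierstrass sigma function, so that $\partial^2\log\sigma=-\wp$. Recall that
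\[\psi_n:=\sigma(nz)/\sigma(z)^{n^2}\]
is the expansion of a rational function on $E_{\Q_p}$ with divisor $[n]^\ast(0)-n^2(0)$, namely the $n$-th division polynomial up to sign. We set
\[\theta(t):=\sigma/t\in1+t\Q_p[[t]],\qquad w_n(t):=\frac{\theta([n](t))}{\theta(t)^{n^2}}=\frac{\psi_n\cdot t^{n^2}}{[n](t)}.\]

\begin{Lemma}\label{l:units}
For all $n\geq1$, we have $w_n\in1+t\Z_p[[t]]$. The function $\psi_p$ is regular on $E\setminus(0)$, and its reduction modulo $p$ is a non-zero constant.
\end{Lemma}
\begin{proof}
On the regular scheme $E$, the divisor of $\psi_n$ is $[n]^\ast(0)-n^2(0)+a\overline E$ for some $a\in\Z$. Hence $w_n\in p^a\Z_p[[t]]^\times$. As $w_n(0)=1$, we have $a=0$. Thus $\psi_n$ is regular on $E\setminus(0)$, and it reduces to a function on $\overline E$ with divisor $[n]^\ast(0)-n^2(0)$. For $n=p$ this divisor is zero, as $[p]$ is purely inseparable on $\overline E$.
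\end{proof}

Let $d\geq2$ and write $(t,r)$ for the variables $(X_1,X_2)$. By the lemma, the tuples
\[\Phi_n:=\Big([n](t),\ (1+r)^{n^2}w_n(t)-1,\ (1+X_3)^n-1,\ \dots,\ (1+X_d)^n-1\Big)\]
have coefficients in $\Z_p$. They are simultaneously linearised by
\[\lambda:=\big(z,\ \log(1+r)-\log\theta(t),\ \log(1+X_3),\ \dots,\ \log(1+X_d)\big),\]
namely we have $\lambda\circ\Phi_n=\diag(n,n^2,n,\dots,n)\lambda$. In particular, they commute.

\begin{Lemma}\label{l:is-pair}
The tuples $f:=\Phi_p$ and $u:=\Phi_{1+p}$ form a Lubin pair with $df\equiv0\bmod p$.
\end{Lemma}
\begin{proof}
The tuple $f$ is finite: a prime ideal containing $p$ and $(f)$ contains $t$, hence also $r$, and it contains $X_3,\dots,X_d$. The matrix $df$ is triangular, and each diagonal entry is $p$ or $p^2$ times a unit. Thus $df(x)$ is invertible for all $x\in D$. The only other non-zero entry is $(1+r)^{p^2}w_p'$. It is divisible by $p$, since $w_p$ reduces to a series in $t^{p^2}$ by Lemma~\ref{l:units}. Finally, the eigenvalues of $du(0)$ are $1+p$ and $(1+p)^2$.
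\end{proof}

\subsection{The obstruction}
Let $\zeta:=\partial\log\theta\in\Q_p[[t]]$. This series converges on the open unit disc, because $\partial\zeta=-\wp-\partial^2\log t$ is bounded. It appears in the differential of the second component of $\lambda$:
\begin{equation}\label{eq:dlambda}
d\lambda_2=\frac{dr}{1+r}-\zeta\,dz.
\end{equation}
The following is a known consequence of supersingularity, see \cite[\S5]{Katz}. We include a direct proof.

\begin{Lemma}\label{l:unbounded}
There is no $c\in\overline\Q_p$ for which $\zeta-cz$ is bounded.
\end{Lemma}
\begin{proof}
Suppose that $c$ exists, and let $L=\Q_p(c)$, with residue field $\kappa$. Then
\[\beta:=\partial\log\sigma-cz=t^{-1}+\dots\in t^{-1}\O_L[[t]][1/p].\]
Taking the logarithmic derivative of $\psi_p$, we find
\[\beta([p](t))-p\beta(t)=\frac{\partial\psi_p}{p\psi_p}.\]
We consider this equation in the fraction field of $\O_L[[t]]$ with its Gauss norm, which is preserved by substitution of $[p](t)$. By Lemma~\ref{l:units}, the right hand side has norm $\leq1$, and it reduces to a regular function $\rho$ on $\overline E\setminus\{0\}$. Hence $|\beta|\leq1$, and the reduction $\overline\beta=t^{-1}+\dots$ satisfies $\overline\beta\circ[p]=\rho$ in $\kappa((t))$.

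In particular, $\rho$ is a $p^2$-th power in $\kappa((t))$. A function on $\overline E_\kappa$ with vanishing differential is a $p$-th power. Applying this twice, we see that $\rho$ lies in $\kappa(\overline E)^{p^2}=[p]^\ast\kappa(\overline E)$. Write $\rho=b\circ[p]$. Then $b$ is regular away from $0$, and its expansion at $0$ is $\overline\beta$. But no function on an elliptic curve has exactly one simple pole and no other pole.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:counterexample}]
Let $(f,u)$ be as in Lemma~\ref{l:is-pair}. Suppose that $h\circ\varphi=f^m\circ h$, where $h$ is finite and $\varphi$ is an endomorphism of a formal group over $\O_L$ with logarithm $\ell$. Then $\varphi$ is finite. Let $A=d\varphi(0)$ and $H:=\lambda\circ h\circ\ell^{-1}\in L[[W_1,\dots,W_d]]^d$, so that
\begin{equation}\label{eq:H}
H(AW)=B\,H(W),\quad\text{where }B=\diag(p^m,p^{2m},p^m,\dots,p^m).
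\end{equation}

Since $h$ is finite, $H$ does not vanish identically on any line through $0$. Restrict \eqref{eq:H} to an eigenline of $A$ with eigenvalue $a$. The terms of lowest degree then show that a positive power of $a$ is an eigenvalue of $B$. Thus $0<|a|<1$. This has two consequences.

First, $H$ is polynomial. Indeed, its part of degree $i$ vanishes unless some product of $i$ eigenvalues of $A$ is an eigenvalue of $B$.

Second, $\ell:D\to\overline\Q_p^d$ is surjective. Indeed, its image contains a ball around $0$, and it is stable under $A^{-1}$ because $\varphi$ is surjective on $D$. It follows that a polynomial $Q$ for which $Q\circ\ell$ is bounded must be constant.

We now differentiate $H\circ\ell=\lambda\circ h$, using that $d\ell_1,\dots,d\ell_d$ form a basis of the bounded differentials. As $dz$ is bounded, all partial derivatives of $H_1$ are constant. So $H_1$ is a linear form, and it is non-zero as $h_1\neq0$. After replacing $\ell$ by its image under an element of $\GL_d(L)$, we may assume that $H_1=W_1$, that is, $\ell_1=z\circ h_1$. Then \eqref{eq:dlambda} shows that the series
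\[\frac{\partial H_2}{\partial W_1}\circ\ell+\zeta\circ h_1\qquad\text{and}\qquad\frac{\partial H_2}{\partial W_i}\circ\ell\quad(i\geq2)\]
are bounded. Hence $H_2$ is the sum of a linear form and a polynomial in $W_1$. By \eqref{eq:H}, substitution of $AW$ multiplies $W_1$ by $p^m$ and $H_2$ by $p^{2m}$, so this polynomial has degree $\leq2$. We conclude that $(\zeta-cz)\circ h_1$ is bounded for some $c\in L$.

Since $h_1$ maps $D$ onto the open unit disc, the function $\zeta-cz$ is bounded on this disc. It therefore has bounded coefficients, contradicting Lemma~\ref{l:unbounded}.
\end{proof}

\begin{Remark}
The construction of the $\Phi_n$ also makes sense if $\overline E$ is ordinary. For odd $p$, Mazur--Tate \cite{MT} then provide $c$ such that $\theta_c:=\theta\exp(cz^2)$ is integral. The substitution $1+r\mapsto(1+r)/\theta_c(t)$ turns the $\Phi_n$ into endomorphisms of $\wh E\times\wh{\mathbb G}_m^{d-1}$. The eigenvalues are the same as in the supersingular case. Hence the eigenvalues of $df(0)$ and $du(0)$ alone do not determine whether a Lubin pair comes from a formal group.
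\end{Remark}

\appendix
\section{Recollections on formal linearisation}\label{s:appendix}
For reference, we record the form of Poincar\'e's linearisation theorem used above. Let $L$ be a field.

\begin{Definition}
A matrix $A\in\GL_d(L)$ is \textbf{non-resonant} if none of its eigenvalues is a product of two or more of its eigenvalues, with repetitions allowed.
\end{Definition}

Scalars of infinite order are non-resonant. Over a valued field, so is any invertible matrix whose eigenvalues all have the same absolute value $<1$.

\begin{Lemma}\label{l:resonance}
Let $A\in\GL_d(L)$ be non-resonant.
\begin{enumerate}
\item Let $W$ and $V$ be $d$-tuples of variables. If $\Theta\in L[[W,V]]^d$ satisfies $\Theta(AW,AV)=A\Theta(W,V)$, then $\Theta$ has no terms of total degree $\geq2$.
\item Let $s\in L[[X]]^d$ with $s(0)=0$ and $ds(0)=A$. Then there is a unique $\lambda\in L[[X]]^d$ with $\lambda(0)=0$ and $d\lambda(0)=1$ such that $\lambda\circ s=A\lambda$. Any $s'$ with $s'(0)=0$ that commutes with $s$ satisfies $\lambda\circ s'=ds'(0)\lambda$.
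\end{enumerate}
\end{Lemma}
\begin{proof}
Consider the operator $\Theta\mapsto A^{-1}\Theta(AW,AV)$ on tuples that are homogeneous of degree $i\geq2$. Each of its eigenvalues is a product of $i$ eigenvalues of $A$, divided by one eigenvalue of $A$. Hence $1$ is not an eigenvalue, which proves (1). For the same reason, the equation $A^{-1}\lambda\circ s=\lambda$ can be solved uniquely, one degree at a time. Finally, $\lambda\circ s'\circ\lambda^{-1}$ commutes with $A$, so it is linear by (1).
\end{proof}

\end{document}
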